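# Boolean edge CSPs with arbitrary delta-matroid constraints are solvable in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Boolean edge CSP is a Boolean constraint satisfaction problem in which every variable occurs twice. Feder (2001) reduced the classification of these problems, for languages with constants, to the case in which every constraint is a delta-matroid. That case has remained open, with algorithms known only for subclasses. We solve it for all explicitly listed delta-matroids in deterministic time $N^{O(\log N)}$ and polynomial space. Consequently, unless NP has quasi-polynomial algorithms, Feder's NP-hard languages are the only NP-hard ones. Whether the running time can be made polynomial remains open.

## 1. Introduction

For a Boolean tuple $\alpha$, let $\alpha\oplus h$ be $\alpha$ with coordinate $h$ flipped. A nonempty Boolean relation $D$ is a *delta-matroid* [2] if it has the following exchange property. Whenever $\alpha,\beta\in D$ differ at $h$, either $\alpha\oplus h\in D$, or $\alpha\oplus h\oplus k\in D$ for some other coordinate $k$ at which they differ. It is *even* if all its tuples have the same parity.

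An *instance* is a multigraph $(V,E)$ with a delta-matroid $D_v$ on the half-edges at each vertex $v$, given as a list of tuples. A *labeling* $z$ chooses a *state* $z_v\in D_v$ for every $v$. An edge is a *defect* of $z$ if its two half-edges receive different values. A *solution* is a labeling with no defect, and a *near-solution* is one with exactly one defect.

For a finite set $\Gamma$ of nonempty Boolean relations, $\mathrm{EdgeCSP}(\Gamma)$ is the problem of deciding whether a solution exists when the vertex relations come from $\Gamma$, whether or not they are delta-matroids.

### Previous results

Suppose $\Gamma$ contains the constants $\{0\}$ and $\{1\}$. Schaefer [13] proved that the unrestricted problem $\mathrm{CSP}(\Gamma)$ is in P if $\Gamma$ is Horn, dual Horn, bijunctive or affine, and is NP-complete otherwise. Feder [6] proved that in the latter case $\mathrm{EdgeCSP}(\Gamma)$ is also NP-complete, provided some relation of $\Gamma$ is not a delta-matroid.

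Polynomial algorithms are known for the following classes of delta-matroids:

- symmetric ones (Cornuéjols [4]);
- compact ones (Istrate [9]);
- co-independent ones (Feder [6]);
- local ones (Dalmau and Ford [5]);
- linear and binary ones (Geelen, Iwata and Murota [8]; see also [5]);
- zebra delta-matroids (Feder and Ford [7]).

The strongest result for listed relations is due to Kazda, Kolmogorov and Rolínek [11]. They give a polynomial algorithm for even delta-matroids and extend it to *efficiently coverable* ones, which include the classes above. Shao and Živný [15] record the general classification as open, with the conjecture that all delta-matroids are tractable. To my knowledge, no subexponential algorithm was known for the general case.

Not every delta-matroid is coverable. Consider
$$D=\{(a,b,c,d): a+b+c\text{ is even}\}\cup\{1111\}.$$
The tuples outside $D$ are $1110$, where any flip leads into $D$, and those with $a+b+c=1$, where any flip of $a$, $b$ or $c$ does. Hence $D$ is a delta-matroid. A cover at $0000$ in the sense of [11] would be an even delta-matroid containing $0000$, $1100$ and $1111$. By exchange it would contain one of $1001,0101,0011$. The definition of a cover would then force one of $1000,0100,0010$ into $D$, which is false.

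### New results

**Theorem 1.** There is a deterministic algorithm that finds a solution of any instance, or reports that none exists, in time $N^{O(\log(t+2))}$ and polynomial space. Here $N$ is the input size and $t\le |E|$ is the number of edges incident with a vertex whose relation is not even. Arities are unrestricted.

**Corollary 2.** Let $\Gamma$ be finite and contain the constants.

1. If $\Gamma$ is Horn, dual Horn, bijunctive or affine, or if all its relations are delta-matroids, then $\mathrm{EdgeCSP}(\Gamma)$ is solvable in time $N^{O(\log N)}$.
2. Otherwise $\mathrm{EdgeCSP}(\Gamma)$ is NP-complete.

The corollary follows from Theorem 1 and the theorems of Schaefer and Feder. It determines exactly which of these problems are NP-hard, assuming $\mathrm{NP}\not\subseteq\mathrm{DTIME}(N^{O(\log N)})$. This assumption follows from the Exponential Time Hypothesis. I do not prove the stronger conjecture that the delta-matroid case is in P.

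**Corollary 3.** A labeling with the fewest defects can be found in time $N^{O(\log N)}$. Equivalently, delta-matroid parity can be solved in this time for direct sums of explicitly listed delta-matroids.

The lists cannot be replaced by oracles, since matroid parity already requires exponentially many oracle queries [10].

### Method and credit

One step resembles an idea of Arulselvan, Cseh, Groß, Manlove and Matuschke [1]. They solve matching with lower quotas, for upper quotas at most two, by concentrating all slack at one vertex. They enumerate that vertex's degree and then observe that only its parity matters.

Section 3 also uses parity at one vertex, for arbitrary delta-matroids. If one suitably chosen vertex is pinned to a state of the opposite parity, it suffices to solve the remaining instance *up to one defect*. Related parity arguments for degree constraints are due to Cornuéjols [4] and Sebő [14].

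Section 4 exploits this slack. Since we may stop at one defect, we always have two to work with. We hold one still and move the other. This partitions the edges into classes that play the role of blossoms, and it lets us recurse only on instances of half the size.

Maintaining a list of almost-solutions follows a matching algorithm in Lovász and Plummer [12, Chapter 9]. Our partition is analogous to the equivalence relation in the Tutte–Lovász proof of Tutte's theorem (see [14]). Lemmas 4 and 5 below are standard delta-matroid facts (compare [2, 3, 11]), proved here for completeness.

The only external result used to prove Theorem 1 is the polynomial algorithm of [11] for even instances. The bound $N^{O(\log N)}$ does not need it.

## 2. Moving defects

We assume there are no loops, since a loop can be subdivided by a vertex with relation $\{00,11\}$.

Write $e(h)$ for the edge of a half-edge $h$, and $\operatorname{def}(z)$ for the set of defects of $z$. For $A\subseteq E$, a subscript $A$ denotes restriction to the half-edges of $A$, as in $z_A$, $z_{v,A}$ and $\gamma_A$. Distances are Hamming distances. We write $S+a$ and $S-a$ for adding and removing one element.

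We use three operations on an instance $I$.

- **Pinning** replaces $D_v$ by a singleton $\{\alpha\}$.
- The **slice** $I[z,A]$ has edge set $A$ and relations $\{\gamma_A:\gamma\in D_v,\ \gamma\text{ agrees with }z_v\text{ outside }A\}$. Any labeling of the slice can replace $z_A$ in $z$.
- The **projection** $I|A$ has edge set $A$ and relations $\{\gamma_A:\gamma\in D_v\}$. It is satisfiable if $I$ is. Each of its labelings extends to a labeling of $I$.

These operations preserve the exchange property and do not increase the size. An instance obtained by a sequence of them is a *minor* of $I$.

For a delta-matroid $D$ and $\mu\notin D$, put $X(\mu)=\{k:\mu\oplus k\in D\}$.

**Lemma 4.** Suppose $\mu\notin D$ and $X(\mu)\neq\emptyset$.

(a) Every $\beta\in D$ differs from $\mu$ somewhere on $X(\mu)$.

(b) If $\mu'$ agrees with $\mu$ on $X(\mu)$, and $\mu'\oplus h\in D$ for some $h\in X(\mu)$, then $\mu'\notin D$ and $X(\mu')=X(\mu)$.

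*Proof.* (a) Take $h\in X(\mu)$. If $\beta$ agrees with $\mu$ at $h$, apply exchange to $\mu\oplus h$ and $\beta$ at $h$. This gives $k\in X(\mu)$ at which $\beta$ and $\mu$ differ.

(b) By (a), $\mu'\notin D$ and $X(\mu')\subseteq X(\mu)$. Thus $\mu$ agrees with $\mu'$ on the nonempty set $X(\mu')$. Applying (a) to $\mu'$ gives the reverse inclusion. ∎

Let $z$ be a labeling, and let $h$ be a half-edge at $v$ that belongs to a defect. A *move at $h$* has *intermediate state* $\mu=z_v\oplus h$ and is of one of two kinds.

- If $\mu\in D_v$, the move replaces $z_v$ by $\mu$. It is *absorbing*: the defect disappears.
- Otherwise the move replaces $z_v$ by $\mu\oplus k$ for some $k\in X(\mu)$. The defect travels to $e(k)$, and it cancels with any other defect already there. We allow the trivial choice $k=h$.

A non-absorbing move preserves the parity of every state.

**Lemma 5 (pushing).** Let $z,y$ be labelings and $e\in\operatorname{def}(z)\setminus\operatorname{def}(y)$. In polynomial time we can move the defect $e$, flipping only half-edges that currently differ from $y$, until it is absorbed, cancels with another defect, or reaches an edge of $\operatorname{def}(y)\setminus\operatorname{def}(z)$.

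*Proof.* While the moving defect is not a defect of $y$, exactly one of its half-edges differs from $y$. Move at that half-edge. If the move is not absorbing, Lemma 4(a) lets us choose the second flip toward $y$ as well. The distance to $y$ decreases with every move. ∎

We call this *pushing $e$ toward $y$*. *Pushing $z$ toward $y$* means doing so for each defect outside $\operatorname{def}(y)$ in turn. The result $z'$ satisfies $\operatorname{def}(z')\subseteq\operatorname{def}(y)$ and $|\operatorname{def}(z')|\le|\operatorname{def}(z)|$.

Let $B\subseteq E$. A labeling is *$B$-single* if it has exactly one defect outside $B$, called its *outer defect*. An *escape* is a move of the outer defect that is absorbing or carries it to an edge of $B$.

**Lemma 6 (synchronization).** Suppose that for each $g\notin B$ we are given a $B$-single labeling $y^g$ with outer defect $g$. Given $B$-single labelings $z,z'$, we can do one of the following in polynomial time:

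- find a sequence of moves of the outer defect, starting from $z$ or $z'$, that ends with its first escape; or
- conclude that $I[z,B]=I[z',B]$, and that $z_v$ and $z'_v$ have the same parity outside $B$ for every $v$.

*Proof.* We move the outer defects of both labelings, and stop whenever either admits an escape. Suppose this never happens. Then every intermediate state $\mu$ is infeasible, and $X(\mu)$ contains no half-edge of $B$.

Such a move preserves parities outside $B$. It also preserves the slice on $B$. Indeed, suppose it changes $\mu\oplus h$ to $\mu\oplus k$, and let $\mu'$ agree with $\mu$ outside $B$. By Lemma 4(b), $\mu'\oplus h$ is feasible if and only if $\mu'\oplus k$ is.

It therefore suffices to make $z$ and $z'$ agree outside $B$. We show how to decrease their distance outside $B$ whenever it is positive.

*Case 1: they differ at a half-edge $h$ of the outer defect of $z$.* Move $z$ at $h$, choosing the second flip toward $z'$ by Lemma 4(a). The distance drops by two.

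*Case 2: they agree on that edge.* Then it is the outer defect of both. Choose an edge $g\notin B$ on which they differ, and start pushing the outer defect of $z$ toward $y^g$. Consider each intended move, say at a half-edge $h$ of $v$, with intermediate state $\mu$.

- Suppose $z_v$ and $z'_v$ agree on $X(\mu)$. By Lemma 4(b), the same move is available in $z'$. Make it in both. The set of half-edges on which they differ is unchanged. If they now differ on their common outer defect, go to Case 1. This happens at the latest when the defect reaches $g$.
- Suppose they differ at some $k\in X(\mu)$. Then $k\ne h$. Flip $h$ and $k$ in $z$ only, which leaves the distance unchanged. The new outer defect $e(k)$ of $z$ is not a defect of $z'$, so Case 1 applies.

Each decrease of the distance takes $O(|E|)$ moves. ∎

An *$r$-cover* of an instance is a list that contains, for every edge $e$, a labeling with exactly $r$ defects, one of which is $e$. The next lemma lets us assume that a cover is given.

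**Lemma 7.** Let $I$ be satisfiable and $r\ge1$. Suppose a procedure takes any projection of $I$, together with an $r$-cover of it, and returns a labeling of that projection with fewer than $r$ defects. Then polynomially many calls and polynomial additional time suffice to find a labeling of $I$ with fewer than $r$ defects.

*Proof.* First suppose we have a labeling $z$ with exactly $r$ defects. Maintain a list of labelings with $r$ defects, initially just $z$. Let $W$ be the union of their defect sets. Their restrictions form an $r$-cover of $I|W$.

Call the procedure on $I|W$ and extend its output to a labeling $y$ of $I$. Then $y$ has fewer than $r$ defects in $W$. Push $z$ toward $y$. Either the result has fewer than $r$ defects, or it has a defect outside $W$. In the latter case add it to the list and repeat. This happens at most $|E|$ times.

Now suppose $z$ has $d>r$ defects. Project away $d-r$ of them, apply the preceding argument, and extend the result to $I$. This gives fewer than $d$ defects. Start from any labeling and repeat. ∎

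## 3. One defect is as good as none

**Proposition 8.** Let $I$ be satisfiable and given with a $1$-cover. Suppose a procedure finds a labeling with at most one defect in any satisfiable minor of $I$. On unsatisfiable minors it may report failure. Then polynomially many calls and polynomial additional time suffice to solve $I$.

*Proof.* We may assume $E\ne\emptyset$. Take a near-solution $x$ from the cover. Pushing its defect toward a solution consists of non-absorbing moves followed by one absorbing move. So there are a solution $y$ and a vertex $v$ such that $y_v$ and $x_v$ have opposite parities.

For every vertex $v$ and every $\sigma\in D_v$ of parity opposite to $x_v$, pin $v$ to $\sigma$ and call the procedure. At least one of these instances is satisfiable. We therefore obtain a labeling $x'$ of $I$ that has at most one defect and differs from $x$ in parity at some vertex.

If $x'$ is a solution, we are done. Otherwise apply Lemma 6 to $x$ and $x'$ with $B=\emptyset$. Its second outcome is impossible, so it finds an escape. Since $B=\emptyset$, the escape is absorbing and yields a solution. ∎

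## 4. From two defects to one

Suppose some edges are *marked*. The *weight* of an edge set or an instance is its number of marked edges. Minors inherit the marks.

**Proposition 9.** Let $I$ be satisfiable, of weight at most $t$, and given with a $2$-cover. Suppose an oracle solves minors of $I$ of weight at most $t/2$, returning a solution or reporting that none exists. Then a labeling of $I$ with at most one defect can be found in polynomial time with this oracle.

A pair of edges is *known* if we have stored a labeling, its *witness*, whose defect set is exactly that pair. The cover ensures that every edge lies in a known pair.

*Progress* means finding a labeling with at most one defect, or a labeling with two defects that form an unknown pair. In the first case we finish. In the second we store the new witness and start a new round. There are $O(|E|^2)$ rounds.

We now describe one round. It takes polynomial time and stops as soon as it makes progress. **For the rest of this section, assume that the round makes no progress.** We will derive a contradiction.

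### 4.1 Classes

For all disjoint known pairs $\{e,f\}$ and $\{g,g'\}$, and both choices of $e$, push $e$ in the first witness toward the second witness. Since there is no progress, $\{f,g\}$ or $\{f,g'\}$ is known.

Every edge lies in a known pair. It follows that whenever $\{g,g'\}$ is known and $f\notin\{g,g'\}$, one of $\{f,g\}$ and $\{f,g'\}$ is known. Hence the relation "$e=f$ or $\{e,f\}$ is unknown" is an equivalence relation on $E$. Call its equivalence classes simply *classes*. A pair is known exactly when its edges lie in different classes.

In particular, if a labeling has one defect in a class $B$ and one outside it, then **any escape with respect to $B$ is progress**.

Suppose some class $B$ has weight greater than $t/2$. Use the oracle to solve $I|(E\setminus B)$, and extend the solution to a labeling $y$ of $I$. All defects of $y$ lie in $B$. Take a witness with a defect in $B$ and push its outer defect toward $y$. This produces an escape, and hence progress.

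So every class has weight at most $t/2$.

We will use the following operation. Suppose a labeling has defects $e,f$, and $A$ is a class not containing $f$. To *send $e$ into $A$*, do nothing if $e\in A$. Otherwise choose $a\in A$, push $e$ toward the witness of $\{f,a\}$, and stop when the moving defect first lies in $A$. Without progress this must happen, because the full push would end at $a$.

### 4.2 The instance inside a class

For each class $A$, choose a witness $w$ with a defect in $A$, and put $I_A=I[w,A]$. Write $D_{v,A}$ for its relation at $v$.

Call a labeling $z$ *regular* if it satisfies these three conditions:

- it has exactly two defects, and they lie in different classes;
- for each class $A$ containing a defect, $z_A$ is a near-solution of $I_A$;
- for each other class $A$, we have $z_A=x\oplus k$ for some near-solution $x$ of $I_A$ and some half-edge $k$.

**Lemma 10 (the test).** There is a polynomial-time test that, given a labeling $z$ with two defects, either makes progress or confirms both of the following:

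(i) $I[z,A]=I_A$ for each class $A$ containing a defect of $z$;

(ii) $z$ is regular.

*Proof.* Two defects in the same class are progress. For (i), apply Lemma 6 with $B=A$ to $z$ and the witness defining $I_A$. As the labelings $y^g$, use the witnesses of $\{a,g\}$ for a fixed $a\in A$. An escape is progress, and the other outcome gives (i).

For (ii), it remains to consider each class $A$ without a defect. Send a defect of $z$ into $A$. This flips exactly one half-edge of $A$. Applying part (i) to the resulting labeling shows that its restriction to $A$ is a near-solution of $I_A$. ∎

Test every witness. It follows that every edge of a class $A$ is the defect of some near-solution of $I_A$.

Next call the oracle on each $I_A$. A solution could be substituted into the witness defining $I_A$, giving progress. So **every $I_A$ is unsatisfiable**.

Say that $A$ *meets* $v$ if some edge of $A$ is incident with $v$. In that case define
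$$Q_{v,A}=\{\alpha : I_A\text{ with }v\text{ pinned to }\alpha\text{ is satisfiable}\},$$
where $\alpha$ ranges over all tuples on the half-edges of $A$ at $v$.

**Lemma 11.**

(a) $Q_{v,A}\cap D_{v,A}=\emptyset$.

(b) For every near-solution $x$ of $I_A$, the state $x_v$ has distance exactly one from $Q_{v,A}$.

(c) $Q_{v,A}$ is a delta-matroid.

*Proof.* Part (a) holds because $I_A$ is unsatisfiable.

For (b), push the defect of $x$ toward a near-solution whose defect is incident with $v$. Stop as soon as the moving defect is incident with $v$, possibly at once. No move is absorbing, and no move has yet been made at $v$. Flipping the defect's half-edge at $v$ gives a tuple of $Q_{v,A}$ adjacent to $x_v$. By (a), $x_v$ itself is not in $Q_{v,A}$.

For (c), nonemptiness follows from (b). Replace $D_{v,A}$ by the full Boolean cube. Then $Q_{v,A}$ is the set of states at $v$ in solutions. Let $y,y'$ be solutions that differ at a half-edge $h$ of $v$. Flip $h$ in $y$ and push the resulting defect toward $y'$. This produces a solution. Every move at $v$ is absorbing, so at most one further coordinate at $v$ is flipped, and it is flipped toward $y'$. This is the exchange property. ∎

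The algorithm does not list $Q_{v,A}$. It uses the oracle to compute only the *table*
$$T_{v,A}=\{(\rho,h):\rho\in D_{v,A},\ \rho\oplus h\in Q_{v,A}\}.$$
For each entry, flipping $h$ in the oracle's solution gives a near-solution of $I_A$ with state $\rho$ at $v$ and defect $e(h)$. Store it with the entry. The tables are nonempty by Lemma 11(b), and they require polynomially many oracle calls.

For any tuple $\gamma$ on the half-edges at $v$, define the set of classes it *serves*:
$$S(\gamma)=\{A: A\text{ meets }v\text{ and }\gamma_A\in Q_{v,A}\}.$$
Lemma 11 gives two facts about any regular labeling $z$.

**(R1)** For each class $A$ meeting $v$, the tuple $z_{v,A}$ has distance at most one from $Q_{v,A}$. Moreover, $A\in S(z_v)$ exactly when $A$ contains no defect and $z_A=x\oplus k$ for a near-solution $x$ of $I_A$ and a half-edge $k$ *at $v$*.

**(R2)** If a half-edge $h$ at $v$ belongs to a defect in class $A$, then $A\notin S(z_v)$ and $S(z_v\oplus h)=S(z_v)+A$.

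Suppose a move at $v$ between regular labelings $z,z'$ carries a defect from class $A$ to class $A'$. Applying (R2) to both labelings gives
$$S(z_v)+A=S(z'_v)+A'. \tag{1}$$
Thus moves between regular labelings preserve $|S(z_v)|$ for every $v$.

### 4.3 The remaining steps of the round

Fix a witness $z^0$, and put $s_v=|S(z^0_v)|$.

**Walks.** For each class $B$, obtain a labeling $z^B$ with a defect in $B$. Use $z^0$ if it has one, and otherwise send a defect of $z^0$ into $B$. Then, for each class $A\ne B$, start from $z^B$ and send its other defect into $A$.

Let $\mathcal Z$ be the set of all labelings on these walks, and test them all. They are regular, so by (1) they satisfy $|S(z_v)|=s_v$ for every $v$.

**Local searches.** For each $z\in\mathcal Z$, each defect of $z$, and each vertex $v$ met by the class of that defect, run the following search. Call the chosen defect *active*. The other defect never moves. Begin by processing $z$.

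To *process* a labeling $u$ whose active defect lies in class $C$, do the following for every $(\rho,h)\in T_{v,C}$.

1. Replace $u_C$ by the near-solution stored with $(\rho,h)$. This is valid by Lemma 10(i). The active defect is now $e(h)$.
2. Try every move at $h$, and test each result.
3. Process each result, unless this search has already encountered a labeling with the same state at $v$ and the same class of the active defect.

Each search processes at most $|D_v|\,|E|$ labelings.

This completes the round, which takes polynomial time. The rest of the section is analysis only.

### 4.4 What a round without progress implies

**Lemma 12.** Let $z\in\mathcal Z$ have a defect in a class $A$ meeting $v$. Let $\gamma\in D_v$ satisfy $S(\gamma)\supseteq S(z_v)$.

(a) $A\notin S(\gamma)$.

(b) If $\gamma_A=\rho\oplus h\oplus h'$ for some $(\rho,h)\in T_{v,A}$ and some $h'$, then $\gamma_A\in D_{v,A}$.

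*Proof.* Consider the local search for $z$, this defect, and $v$. Call its intermediate states in step 2 *visited*. Put $U=S(z_v)+A$.

No visited state lies in $D_v$, since an absorbing move is progress. Every move in step 2 leads to a regular labeling. By (R2) and induction along the search, every visited $\mu$ has $S(\mu)=U$.

Let $\mu$ be visited, let $k\in X(\mu)$, and let $C$ be the class of $e(k)$. The move to $\mu\oplus k$ gives a regular labeling with a defect in $C$. Hence
$$C\in U\qquad\text{and}\qquad \mu_C\oplus k\in D_{v,C}. \tag{2}$$
A labeling with this state at $v$ and this active class is processed. So if $\mu_C\oplus k\oplus k'\in Q_{v,C}$, then $\mu\oplus k\oplus k'$ is also visited.

By Lemma 4(a), we can choose $k\in X(\mu)$ at which $\mu$ differs from $\gamma$. Suppose its class $C$ belongs to $S(\gamma)$. Then $\mu_C$ and $\gamma_C$ both lie in $Q_{v,C}$, whereas $\mu_C\oplus k$ does not, by (2) and Lemma 11(a). Exchange in $Q_{v,C}$ gives a visited state that is closer to $\gamma$ and differs from $\mu$ only on $C$.

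For (a), suppose $A\in S(\gamma)$. Then $U\subseteq S(\gamma)$, so this descent applies to every visited state. That is impossible.

For (b), note that processing $z$ visits a state with $\mu_A=\rho\oplus h$. Among visited states with this restriction to $A$, take one closest to $\gamma$. The half-edge $k$ chosen above must belong to $A$, since otherwise the descent applies. Thus $k=h'$, and (2) gives $\gamma_A\in D_{v,A}$. ∎

The next lemma extends this information to states that serve other sets of classes. Fix a vertex $v$ and a class $B$. Let $\mathcal A$ be the set of classes other than $B$ that meet $v$. For a tuple $\gamma$ at $v$, define
$$\delta_B(\gamma)=\sum_{A\in\mathcal A}\operatorname{dist}(\gamma_A,Q_{v,A}).$$

**Lemma 13.** Every $\gamma\in D_v$ satisfies $\delta_B(\gamma)\ge|\mathcal A|-s_v$. If equality holds, there is $\gamma'\in D_v$ with $\gamma'_B=\gamma_B$ and $S(\gamma')\supseteq S(z^B_v)$.

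*Proof.* Form an auxiliary instance $J$ with central vertex $v$ and relation $D_v$. For each $A\in\mathcal A$, add a vertex with relation $Q_{v,A}$, joined to $v$ by one edge for each half-edge of $A$ at $v$. Call these parallel edges *block $A$*. If $B$ meets $v$, add block $B$ in the same way, with the full cube as its relation. By Lemma 11(c), Lemma 5 applies to $J$.

If a labeling $p$ of $J$ has no defect in a block $A\in\mathcal A$, then $A\in S(p_v)$.

A *completion* of a state $\gamma\in D_v$ is a labeling of $J$ that uses $\gamma$ at $v$ and a nearest feasible tuple at every other vertex. It has $\delta_B(\gamma)$ defects, none in block $B$.

For $u\in\mathcal Z$ with a defect in $B$, let $\hat u$ be a completion of $u_v$. By (R1), $\hat u$ has one defect in each block of $\mathcal A\setminus S(u_v)$ and no others. So it has $|\mathcal A|-s_v$ defects.

*The inequality.* Suppose $\delta_B(\gamma)<|\mathcal A|-s_v$. Push a completion of $\gamma$ toward $\hat z^B$. The resulting defect set is a proper subset of $\operatorname{def}(\hat z^B)$. It therefore avoids some block $A^*\in\mathcal A\setminus S(z_v^B)$.

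Follow the walk in $\mathcal Z$ that starts at $z^B$ and sends its outer defect into $A^*$. We claim that every labeling $u$ on this walk satisfies the following.

> $(*)$ We have $A^*\notin S(u_v)$, and some labeling $p$ of $J$ has at most one defect in each block and no defect in the blocks of $S(u_v)+A^*$.

This holds at the start. By (1), the set $S(u_v)$ changes only in a move $u\to u'$ at $v$ that carries the defect from a class $A$ to a different class $A'$. For such a move,
$$A'\in S(u_v)\qquad\text{and}\qquad S(u'_v)=S(u_v)+A-A'.$$
Both classes lie in $\mathcal A$. We have $A\ne A^*$ because the walk has not ended, and $A'\ne A^*$ by $(*)$.

By Lemma 12(a), every labeling of $J$ has a defect in some block of $S(u_v)+A$. So $p$ has a defect in block $A$. Push that defect toward $\hat u'$, which has none in block $A$, and call the result $p'$.

The labeling $p'$ must also have a defect in a block of $S(u_v)+A$. This can only be the pushed defect, which has therefore stopped at a defect of $\hat u'$. Among these blocks, $\hat u'$ has a defect only in $A'$. Thus the defect moved from block $A$ to block $A'$, and $p'$ proves $(*)$ for $u'$.

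At the end of the walk, $u$ has a defect in $A^*$. Then $(*)$ contradicts Lemma 12(a). This proves the inequality. It also shows that every labeling of $J$ has at least $|\mathcal A|-s_v$ defects.

*Equality.* Push a completion of $\gamma$ toward $\hat z^B$. The number of defects is already minimum, so it cannot decrease. No moving defect enters block $B$, because the next move would absorb it at the vertex carrying the full cube. Hence the final state $\gamma'$ at $v$ has $\gamma'_B=\gamma_B$. All final defects are defects of $\hat z^B$, so $S(\gamma')\supseteq S(z^B_v)$. ∎

Call a labeling *balanced* if it is regular and $|S(z_v)|=s_v$ for every $v$. The next lemma covers all balanced labelings, including those the algorithm has never seen.

**Lemma 14.** Every move from a balanced labeling leads to a balanced labeling.

*Proof.* Let $z$ be balanced. Consider a move at a half-edge $h$ of $v$, where the defect $e(h)$ lies in class $A$. Let $F$ be the class of the other defect, and put $\mu=z_v\oplus h$.

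By (R1) and (R2), $S(\mu)=S(z_v)+A$ has size $s_v+1$ and does not contain $F$. Also, $\mu_C$ has distance at most one from $Q_{v,C}$ for every class $C$ meeting $v$.

Let $\gamma\in D_v$ be the new state. If the move is absorbing, then $\gamma=\mu$, and we put $B=F$. Otherwise $\gamma=\mu\oplus k$, and we let $B$ be the class of $e(k)$. In both cases $\gamma$ agrees with $\mu$ outside $B$. With $\mathcal A$ as in Lemma 13,
$$\delta_B(\gamma)=|\mathcal A|-|S(\mu)\setminus\{B\}|.$$

Lemma 13 now forces $B\in S(\mu)$. Hence $B\ne F$, the move is not absorbing, and the two defects remain in different classes. Moreover, equality holds in Lemma 13. So there is $\gamma'\in D_v$ with $\gamma'_B=\gamma_B$ and $S(\gamma')\supseteq S(z^B_v)$.

We have $(z\oplus h)_B=x\oplus j$ for a near-solution $x$ of $I_B$ and a half-edge $j$ at $v$. If $B=A$, take $x=z_A$ and $j=h$. Otherwise $B\in S(z_v)$, and (R1) provides $x$ and $j$. Therefore
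$$(x_v,j)\in T_{v,B}\qquad\text{and}\qquad\gamma'_B=x_v\oplus j\oplus k.$$
Lemma 12(b), applied to $z^B$ and $\gamma'$, gives $\gamma_B\in D_{v,B}$.

On $B$, the new labeling agrees with $x$ away from $v$ and has one defect. It is therefore a near-solution of $I_B$. If $A\ne B$, its restriction to $A$ is $z_A\oplus h$, where $z_A$ is a near-solution of $I_A$. All other classes are unchanged. So the new labeling is regular, and by (1) it is balanced. ∎

*Proof of Proposition 9.* The labeling $z^0$ is balanced. By Lemma 14, every labeling reachable from it by moves has two defects. But $I$ is satisfiable, and pushing $z^0$ toward a solution removes all defects. This contradiction shows that every round makes progress. ∎

## 5. Proofs of the main results

*Proof of Theorem 1.* Mark the edges incident with a vertex whose input relation is not even. We solve all minors of the input by recursion on their weight. Each minor has size at most $N$.

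**Weight zero.** Every vertex of positive degree has a relation obtained from an even delta-matroid by fixing and projecting coordinates. That even delta-matroid is an input relation or a singleton. Fixing coordinates preserves evenness, so each such relation is a projection of an even delta-matroid whose list we know.

Restore the projected coordinates as dangling half-edges. Take two copies of the resulting instance and join corresponding dangling half-edges, as in Feder [6]. The doubled instance has only even relations. A solution of it restricts to a solution of the minor. Conversely, a solution of the minor can be extended and used in both copies. By [11], an instance with explicitly listed even delta-matroids can be solved in polynomial time.

**Weight at most $t$, where $t\ge1$.** Use the recursive algorithm as the oracle for weight at most $\lfloor t/2\rfloor$.

Proposition 9 and Lemma 7 with $r=2$ find a labeling with at most one defect in any satisfiable minor of weight at most $t$. Given this procedure, Proposition 8 and Lemma 7 with $r=1$ find a solution of any such minor.

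All loops in these procedures have polynomial bounds that do not depend on satisfiability. A procedure reports failure if it does not obtain the outcome promised for satisfiable inputs. A satisfiable minor always yields a solution, and every claimed solution is checked. So overall failure correctly indicates unsatisfiability.

**Complexity.** For an absolute constant $c$, the running time satisfies
$$\tau(0)\le N^c,\qquad \tau(t)\le N^c\bigl(1+\tau(\lfloor t/2\rfloor)\bigr).$$
Hence $\tau(t)=N^{O(\log(t+2))}$. The recursion has logarithmic depth, and each level uses polynomial space. ∎

If we instead mark every edge, the weight-zero case has no edges and is trivial. This gives the bound $N^{O(\log N)}$ without using [11].

*Proof of Corollary 3.* To test whether some labeling has at most $d$ defects, we collect the defects at dummy vertices, as the dummy post of [1] collects unmatched applicants.

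Subdivide each edge by a vertex with relation $\{(a,b,c):a+b+c\text{ is even}\}$, where $a$ and $b$ face the original endpoints. Join its third half-edge to a new vertex with relation
$$\{(c,q_1,\dots,q_d):q_1+\dots+q_d=c\}.$$
For each $i\le d$, join all the half-edges $q_i$ to one dummy vertex whose relation allows at most one $1$.

All these relations are delta-matroids with lists of polynomial size. A solution of the new instance is exactly a labeling of the original instance together with an injection from its defects into $\{1,\dots,d\}$. Apply Theorem 1 for $d=0,\dots,|E|$. ∎
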